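\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\df}{\mathsf d}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Uniqueness for quasilinear equations with measure data]{On the uniqueness problem for mixed local and nonlocal quasilinear equations with measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for a mixed local and nonlocal operator of $p$-Laplace type, with an arbitrary finite signed measure as the source, has exactly one solution obtained by approximation. The result holds for every $1<p<\infty$, in every bounded open set and for measurable coefficients. The nonlocal term may vanish. In particular, renormalized solutions of $-\Delta_pu=\mu$ are unique for all finite measures $\mu$. We also obtain a comparison principle, continuous dependence on the measure, and uniqueness for the parabolic problem with a time independent source. The proof combines an energy estimate for the quotient of two solutions with a weighted commutator estimate.
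\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the mixed local and nonlocal quasilinear problem
\begin{equation}\label{main}
\M u:=\mathcal Lu-\dv\B(x,\nabla u)=\mu\ \text{ in }\Om,\qquad u=0\ \text{ in }\R^N\setminus\Om,
\end{equation}
and with the corresponding evolution equation
\begin{equation}\label{par}
\partial_tu+\M u=\mu\ \text{ in }\Om\times(0,T).
\end{equation}
Here $\Om\subset\R^N$, $N\ge2$, is any bounded open set and $\mu$ is a finite signed Radon measure on $\Om$. We fix $1<p<\infty$, $0<s<1$ and $\Lambda\ge1$, and write $J(t)=|t|^{p-2}t$. The nonlocal operator is
\[
\mathcal Lu(x)=\mathrm{P.V.}\int_{\R^N}J\big(u(x)-u(y)\big)K(x,y)\,dy,
\]
where $K$ is measurable and symmetric, and
\begin{equation}\label{kernel}
0\le K(x,y)\le\Lambda|x-y|^{-N-ps}.
\end{equation}
The field $\B:\R^N\times\R^N\to\R^N$ is measurable in $x$ and continuous in $\xi$, and satisfies
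\begin{gather}
\B(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad|\B(x,\xi)|\le\Lambda|\xi|^{p-1},\label{growth}\\
\B(x,\lambda\xi)=J(\lambda)\B(x,\xi)\quad\text{for every }\lambda\in\R.\label{hom}
\end{gather}
It is also uniformly monotone in the following sense. Let $\D(x,\xi,\xi')=(\B(x,\xi)-\B(x,\xi'))\cdot(\xi-\xi')$. For every $\delta>0$ there is $C_\delta>0$ such that
\begin{equation}\label{mon}
|\xi-\xi'|^p\le\delta\big(|\xi|^p+|\xi'|^p\big)+C_\delta\D(x,\xi,\xi')\quad\text{for all }x,\xi,\xi'.
\end{equation}
In particular $\D>0$ when $\xi\ne\xi'$. A field given only for $x\in\Om$ is extended by $|\xi|^{p-2}\xi$.

The model case is
\begin{equation}\label{model}
c\,(-\Delta_p)^su-\Delta_pu=\mu,\qquad c\ge0.
\end{equation}
Condition \eqref{mon} follows from the usual inequality $\D\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2$. By compactness, it also holds for every strictly monotone field that satisfies \eqref{hom} and does not depend on $x$. Thus the local part may be the pseudo $p$-Laplacian or the Finsler $p$-Laplacian of a strictly convex $C^1$ norm. Each of these fields may be multiplied by a measurable coefficient with values between two positive constants.

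We first recall the earlier work. Garain and Kinnunen \cite{GKp} showed that weak subsolutions of mixed parabolic equations are locally bounded. They also showed that weak supersolutions which are bounded below have lower semicontinuous representatives, whose values are determined by earlier times. The stationary theory is in \cite{GKe}, and gradient regularity is studied in \cite{DFM,APT,Nak}. A supersolution solves the equation with a nonnegative measure as the source. Potential estimates in terms of the source are found in \cite{KM,KMS,BS} for local, nonlocal and mixed operators, respectively. This leads to a basic question: do the measure and the boundary values determine the function?

Already for $K=0$ this is a well-known problem. Distributional solutions are not unique, even for linear equations, by an example of Serrin \cite{Ser}. One therefore works with limits of finite energy solutions (Boccardo--Gallou\"et \cite{BG}), with superharmonic functions (Kilpel\"ainen--Mal\'y \cite{KM}), or with renormalized solutions (Dal Maso--Murat--Orsina--Prignet \cite{DMOP}). Uniqueness is immediate for $p>N$. It is known for linear equations \cite{Sta}, for $p=N$ \cite{GIS,DHM}, for measures that vanish on sets of zero $p$-capacity \cite{B6,BGO}, and for the $p$-Laplacian with a Dirac mass \cite{KV}. For general measures, \cite{DMOP} contains conditional results, which assume for example that the difference of the two solutions is bounded. To our knowledge, the case $1<p<N$, $p\ne2$, has remained open, even for the $p$-Laplacian and nonnegative measures; see also \cite{KKT,PV}.

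We settle this question for \eqref{main}. Our main result (Theorem \ref{thm1}) states that, however $\mu$ is approximated, the solutions converge to one and the same function, as long as the total variations stay bounded and no mass escapes to the boundary. This gives a comparison principle and continuous dependence on the measure (Theorem \ref{thm2}). For $K=0$, it gives the uniqueness of renormalized solutions, and it shows that a semicontinuous supersolution is determined at every point by its measure and its zero boundary values (Theorem \ref{thm3}). We also deduce uniqueness for \eqref{par} when $p>\frac{2N}{N+1}$ (Theorem \ref{thm4}). We do not treat purely nonlocal operators, fields without the homogeneity \eqref{hom}, or singular sources that vary in time.

The proof compares two solutions $u,v$ with a supersolution $V\ge1$ that dominates both. The integral of $V^{-1}|\nabla V|^p$ may diverge, but only logarithmically. The first step shows that the integral of $V^{-1}\D(x,\nabla u,\frac uV\nabla V)$ converges. Hence $u/V$ and $v/V$ vary slowly where $V$ is large. The second step shows that these two quotients agree there. It uses that a power of $V$ with exponent larger than $p-1$ is a Muckenhoupt $A_1$ weight.

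The tools have earlier sources. Quotients of solutions appear as test functions in Picone type arguments, as in D\'iaz--Sa\'a \cite{DS}. The commutator estimate is proved by the analytic method of Coifman--Rochberg--Weiss \cite{CRW}. Perturbed Hodge decompositions were introduced by Iwaniec--Sbordone \cite{IS} and were applied to uniqueness for $p=N$ in \cite{GIS}. Muckenhoupt weights were applied to very weak solutions by Bul\'i\v cek--Diening--Schwarzacher \cite{BDS}.

Section 2 contains the definitions and four auxiliary lemmas. The uniqueness theorem is proved in Section 3, and its consequences are derived in Section 4.

\section{Functional setting and auxiliary results}

\subsection{Notation}
We write $p'=\frac p{p-1}$ and $T_kt=\max\{-k,\min\{t,k\}\}$. For a weight $\omega$ we set $\|F\|_{q,\omega}=(\int|F|^q\omega\,dx)^{1/q}$. We let
\[
\df u(x,y)=u(x)-u(y),\qquad d\sigma=\tfrac12K(x,y)\,dx\,dy,\qquad\E(u,\phi)=\iint J(\df u)\,\df\phi\,d\sigma,
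\]
where double integrals are over $\R^N\times\R^N$. The variable $x$ is omitted from $\B$ and $\D$. We set $\beta_*=\frac{N(p-1)}{N-p}$ if $p<N$ and $\beta_*=\infty$ otherwise, so that $\beta_*>p-1$. The letter $C$ stands for constants that do not depend on the indices $n,k$ or on the parameters $t,\eps$.

\subsection{Sobolev spaces and approximating sequences}
Functions in $W_0^{1,p}(\Om)$ are extended by zero. If $u$ is finite a.e.\ and $T_ku\in W_0^{1,p}(\Om)$ for all $k$, then $\nabla u$ denotes the function that equals $\nabla T_ku$ a.e.\ on $\{|u|<k\}$.

Every $\phi\in W_0^{1,p}(\Om)$ is the $W^{1,p}$-limit of functions $\phi_j$ such that
\begin{equation}\label{cut}
\operatorname{supp}\phi_j\Subset\Om\quad\text{and}\quad|\phi_j|\le|\phi|.
\end{equation}
Indeed, choose $\varphi_j\in C_c^\infty(\Om)$ tending to $\phi$, and let $\phi_j=\min\{\phi_+,(\varphi_j)_+\}-\min\{\phi_-,(\varphi_j)_-\}$.

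By splitting the integral at $|x-y|=r$, we get
\begin{equation}\label{interp}
\iint|\df\phi|^p\,d\sigma\le C\Big(r^{(1-s)p}\|\nabla\phi\|_{L^p}^p+r^{-sp}\|\phi\|_{L^p}^p\Big)\quad\text{for all }r>0.
\end{equation}
Hence the formula $\langle\M u,\phi\rangle=\int\B(\nabla u)\cdot\nabla\phi\,dx+\E(u,\phi)$ defines a bounded, continuous and coercive operator $\M:W_0^{1,p}(\Om)\to W^{-1,p'}(\Om)$. For every nondecreasing function $h$,
\begin{equation}\label{sign}
\big(J(\df u)-J(\df v)\big)\,\df\big(h(u-v)\big)\ge0.
\end{equation}
Thus $\M$ is strictly monotone, and it is a bijection by the Browder--Minty theorem. Its inverse is continuous by \eqref{mon}. Testing with $(u-v)_+$ gives the comparison principle for finite energy solutions.

\begin{Definition}\label{def}
A sequence of finite signed Radon measures $\mu_n$ on $\Om$ converges tightly to $\mu$ if
\begin{enumerate}
\item[(a)] $\mu_n\to\mu$ in the sense of distributions in $\Om$, and
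\item[(b)] $\sup_n|\mu_n|(\Om)<\infty$, and for every $\delta>0$ there is a compact set $S\subset\Om$ such that $\sup_n|\mu_n|(\Om\setminus S)\le\delta$.
\end{enumerate}
A sequence $u_n\in W_0^{1,p}(\Om)$ is an approximating sequence for $\mu$ if the distributions $\M u_n$ are finite measures that converge tightly to $\mu$.
\end{Definition}

Condition (b) is equivalent to $\sup_n\int\varpi\,d|\mu_n|<\infty$ for some continuous function $\varpi:\Om\to[1,\infty)$ with compact sublevel sets. Every $\mu$ has an approximating sequence, namely
\begin{equation}\label{canon}
u_n=\M^{-1}\big(\rho_{r_n}*(\chi_{\Om_n}\mu)\big).
\end{equation}
Here the sets $\Om_n\Subset\Om$ increase to $\Om$, $\rho_r$ is a standard mollifier and $r_n\to0$ sufficiently fast.

\subsection{Auxiliary results}
The first lemma allows us to work with bounded sources.

\begin{Lemma}\label{smooth}
Let $u\in W_0^{1,p}(\Om)$ and assume that $\M u=\mu$ is a measure with $\int\varpi\,d|\mu|\le M$, where $\varpi\ge1$ is continuous and $M>0$. Then
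\begin{equation}\label{dual}
|\langle\M u,\phi\rangle|\le M\|\phi/\varpi\|_{L^\infty}\quad\text{for every }\phi\in W_0^{1,p}(\Om).
\end{equation}
Moreover, $\M u$ is the limit in $W^{-1,p'}(\Om)$ of functions $f\in L^\infty(\Om)$ with $\int\varpi|f|\,dx\le M$.
\end{Lemma}

\begin{proof}
Inequality \eqref{dual} is clear for $\phi\in C_c^\infty(\Om)$. It extends to $W_0^{1,p}(\Om)$ by \eqref{cut} and mollification. The functions $f$ in the statement form a convex set, and the supremum of $\int f\phi\,dx$ over this set is $M\|\phi/\varpi\|_{L^\infty}$. Since $W_0^{1,p}(\Om)$ is reflexive, the second claim follows from \eqref{dual} and the Hahn--Banach theorem.
\end{proof}

The next compactness result is standard for $K=0$; see \cite{BG,B6}.

\begin{Lemma}\label{compact}
Let $u_n\in W_0^{1,p}(\Om)$ and assume that $\M u_n$ are measures with total variation at most $M$. Then
\begin{equation}\label{apriori}
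\int_\Om|\nabla T_tu_n|^p\,dx\le\Lambda Mt\quad\text{and}\quad\int_\Om|u_n|^\beta\,dx\le C
\end{equation}
for $t>0$ and $0<\beta<\beta_*$. Along a subsequence, $u_n\to u$ and $\nabla u_n\to\nabla u$ a.e., where $T_tu\in W_0^{1,p}(\Om)$ for all $t$ and $u$ satisfies \eqref{apriori}.
\end{Lemma}

\begin{proof}
Testing with $T_tu_n$ and using \eqref{sign} and \eqref{dual} gives the first bound. If $W_0^{1,p}(\Om)\subset L^q(\Om)$, it implies $|\{|u_n|\ge t\}|\le Ct^{-q/p'}$, and the second bound follows. By the Rellich theorem applied to the truncations, a subsequence converges a.e.

Since $|\{|\nabla u_n|>L\}|\le|\{|u_n|\ge t\}|+CtL^{-p}$, the gradients are bounded in measure. Testing with $T_\delta(u_n-u_m)$ gives
\[
\int_{\{|u_n-u_m|<\delta\}}\D(\nabla u_n,\nabla u_m)\,dx\le2M\delta .
\]
By \eqref{mon}, $\D(\xi,\xi')\ge c(L,\lambda)>0$ if $|\xi|,|\xi'|\le L$ and $|\xi-\xi'|\ge\lambda>0$. Hence $\nabla u_n$ is a Cauchy sequence in measure. Its limit is $\nabla u$, because $T_tu_n\to T_tu$ weakly in $W_0^{1,p}(\Om)$.
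\end{proof}

From now on we fix a ball $B=B_R(0)$ with $\Om\Subset B$, the ball $B'=B_{20R}(0)$, and an exponent
\[
p-1<\beta<\min\{p,\beta_*\}.
\]
The following weak Harnack inequality is due to Trudinger \cite{Tru} for $K=0$. For the mixed $p$-Laplacian it is proved in \cite{GKe}. We check that it holds under our assumptions.

\begin{Lemma}\label{harnack}
Let $0\le U\in W_0^{1,p}(B')$ satisfy $\M U\ge0$ in $B'$, and let $V=1+U$. There is $C_0=C_0(N,p,s,\Lambda,\beta,R)$ such that
\begin{equation}\label{A1}
\fint_{B_r(x)}V^\beta\,dy\le C_0V(x)^\beta\quad\text{for a.e.\ }x\in B\text{ and all }0<r\le4R.
\end{equation}
\end{Lemma}

\begin{proof}
Let $q>0$ and let $0\le\eta\le1$ be an $L$-Lipschitz function with compact support in $B'$, where $L\ge\frac1{40R}$. Consider $x,y$ with $V(x)\ge V(y)$, and put $\ell=V(y)/V(x)$. The quantity $Q=J(\df V)\,\df(\eta^pV^{-q})$ can be positive only if $\eta(y)<\ell^{q/p}\eta(x)$. In that case $\df\eta\ge\min\{1,q/p\}(1-\ell)\eta(x)$, and therefore
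\[
Q\le p\,V(x)^{p-1-q}(1-\ell)^{p-1}\eta(x)^{p-1}\df\eta\le C(1+q^{1-p})V(x)^{p-1-q}|\df\eta|^p .
\]
By \eqref{kernel}, $\int|\df\eta|^pK\,dy\le CL^{sp}\le CL^p$. Testing with $\eta^pV^{-q}$ and applying Young's inequality, we obtain
\begin{equation}\label{cacc}
\int\eta^pV^{-1-q}|\nabla V|^p\,dx\le C(1+q^{-p})L^p\int_{\{\eta>0\}}V^{p-1-q}\,dx .
\end{equation}
The Moser iteration in \cite{Tru}, see also \cite[Chapter 3]{HKM}, uses the equation only through \eqref{cacc}. The case $q=p-1$ bounds $\log V$ in BMO. The case $q>p-1$ bounds the infimum from below by a mean with a negative exponent. The case $q<p-1$ gives reverse H\"older inequalities for positive exponents below $\beta_*$. Thus $\fint_{B_r(x)}V^\beta\le C_0\operatorname{ess\,inf}_{B_r(x)}V^\beta$, which implies \eqref{A1} at the Lebesgue points of $V$.
\end{proof}

Let $\Gamma$ be the fundamental solution of the Laplacian. For a compactly supported vector field $F\in L^p$ we set
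\[
PF=\nabla\sum_{i=1}^N\partial_i\Gamma*F_i .
\]
The entries of $P$ are second order Riesz transforms, and $P\nabla\Phi=\nabla\Phi$ for compactly supported $\Phi\in W^{1,p}$.

\begin{Lemma}\label{weights}
Assume that $V\ge1$ satisfies \eqref{A1}, and let $p-1<a_0<\beta$. Let $F$ and $X$ be vector fields that vanish outside a compact subset of $B$.
\begin{enumerate}
\item[(a)] If $0\le a\le a_0$ and $\|F\|_{p,V^a}<\infty$, then $\|\rho_r*F-F\|_{p,V^a}\to0$ as $r\to0$.
\item[(b)] For $0\le a\le a_0$ we have $\|\chi_BPF\|_{p,V^a}\le C\|F\|_{p,V^a}$, with $C$ independent of $a$.
\item[(c)] For all sufficiently small $\eps>0$, whenever the right-hand side is finite,
\begin{equation}\label{comm}
\bigg|\int X\cdot\big(V^{-\eps}PF-P(V^{-\eps}F)\big)\,dx\bigg|\le C\eps\,\|X\|_{p',V^{-1-\eps}}\|F\|_{p,V^{p-1-\eps}} .
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) By Jensen's inequality and \eqref{A1}, we have $\rho_r*V^a\le CV^a$ in $B$. Hence mollification is uniformly bounded in the weighted norm. The claim follows from the density of continuous functions.

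(b) Let $\omega$ be the Hardy--Littlewood maximal function of $V^\beta\chi_B$. By \eqref{A1}, $V^\beta\le\omega\le CV^\beta$ a.e.\ in $B$. By the Coifman--Rochberg theorem \cite{CR}, $\omega^{a/\beta}$ is an $A_1$ weight with constant at most $C(N)/(1-a_0/\beta)$. Calder\'on--Zygmund operators are bounded on $L^p$ with an $A_1$ weight, with a bound depending on the weight only through this constant \cite{CF}. This gives (b).

(c) Choose $z_0>0$ such that $0\le p-1-p\operatorname{Re}z\le a_0$ for all complex $z$ with $|z|\le z_0$. Put $Y=V^{-\eps/p'}X$, $H=V^{-\eps/p}F$ and
\[
g(z)=\int Y\cdot V^{-z}P(V^zH)\,dx,\qquad|z|\le z_0 .
\]
By H\"older's inequality and (b), $|g(z)|\le C\|Y\|_{p',V^{-1}}\|H\|_{p,V^{p-1}}$. If $Y$ and $H$ are bounded and vanish outside some set $\{V\le t\}$, then $g$ is entire. By density, $g$ is holomorphic in $\{|z|<z_0\}$ in general. The left-hand side of \eqref{comm} equals $|g(\eps/p)-g(-\eps/p')|$. Thus \eqref{comm} follows from Cauchy's estimate for $\eps\le z_0/2$.
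\end{proof}

\section{Uniqueness result}

The following theorem is the main result of the paper. Its proof relies on Lemmas \ref{nonlocal}--\ref{flux} below.

\begin{Theorem}\label{thm1}(\textbf{Uniqueness})
Assume \eqref{kernel}--\eqref{mon} and let $\mu$ be a finite signed Radon measure on $\Om$. There is a function $u=\G[\mu]$ such that every approximating sequence $u_n$ for $\mu$ satisfies $u_n\to u$ and $\nabla u_n\to\nabla u$ in measure. Moreover, $T_ku\in W_0^{1,p}(\Om)$ for all $k>0$, and
\begin{equation}\label{distr}
\int_\Om\B(\nabla u)\cdot\nabla\phi\,dx+\E(u,\phi)=\int_\Om\phi\,d\mu\quad\text{for every }\phi\in C_c^\infty(\Om).
\end{equation}
\end{Theorem}

\begin{proof}
Let $u_n$ and $v_n$ be approximating sequences for $\mu$ that converge a.e., together with their gradients, to $u$ and $v$. By Lemma \ref{compact} and \eqref{canon}, it suffices to prove that $u=v$ and that \eqref{distr} holds. By Lemma \ref{smooth} and the continuity of $\M^{-1}$, we may assume that $f_n=\M u_n$ and $g_n=\M v_n$ belong to $L^\infty(\Om)$.

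Let $F_n=|f_n|+|g_n|$, extended by zero, and let $U_n\in W_0^{1,p}(B')$ solve $\M U_n=F_n$ in $B'$. Comparison gives $U_n\ge0$. Testing with $(\pm u_n-U_n)_+$ and $(\pm v_n-U_n)_+$, which belong to $W_0^{1,p}(\Om)$, then gives
\[
|u_n|\le U_n\quad\text{and}\quad|v_n|\le U_n .
\]
By Lemma \ref{compact} in $B'$, we may assume that $U_n\to U$ and $\nabla U_n\to\nabla U$ a.e. We set
\[
V_n=1+U_n,\qquad E_n=|\nabla u_n|^p+|\nabla v_n|^p+|\nabla V_n|^p,
\]
and define $V$ and $E$ in the same way from the limits. By Lemmas \ref{compact} and \ref{harnack}, $V_n$ satisfies \eqref{A1} and
\begin{equation}\label{b1}
\int_{\{V_n<t\}}E_n\,dx\le Ct\quad\text{for }t\ge1,\qquad\int_{B'}V_n^\beta\,dx\le C .
\end{equation}
Integration in $t$, followed by H\"older's inequality, gives
\begin{equation}\label{b2}
\int E_nV_n^{-1-\eps}\,dx\le\frac C\eps\quad\text{for }0<\eps\le1,\qquad\int E_n^{1/p'}V_n^\kappa\,dx\le C .
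\end{equation}
Here $\kappa\in(0,1)$ is fixed so small that $\kappa p+(1+\kappa)(p-1)\le\beta$. By Fatou's lemma, \eqref{A1}, \eqref{b1} and \eqref{b2} also hold for $V$ and $E$.

For a function $H$ on $\Om$ we write
\begin{equation}\label{mean}
[H]_\eps=\eps\int_\Om HV^{-1-\eps}\,dx,
\end{equation}
and we call $H$ \emph{negligible} if $[\,|H|\,]_\eps\to0$ as $\eps\to0$. Finally, let
\[
G=\B(\nabla u)-\B(\nabla v),\qquad w=u-v,\qquad\chi_k=\min\{1,(2-V/k)_+\}.
\]
Equation \eqref{distr} is part of Lemma \ref{test}. The function $\psi_k=\chi_kT_1w=\chi_kT_1(T_{2k}u-T_{2k}v)$ belongs to $W_0^{1,p}(\Om)$ and vanishes on $\{V\ge2k\}$. By Lemma \ref{test} (ii),
\begin{equation}\label{last}
\int_{\Om\cap\{|w|<1\}}\chi_k\,\D(\nabla u,\nabla v)\,dx=I_1+I_2,
\end{equation}
where
\[
I_1=\frac1k\int_{\Om\cap\{k<V<2k\}}T_1w\;G\cdot\nabla V\,dx\quad\text{and}\quad I_2=\E(v,\psi_k)-\E(u,\psi_k).
\]
\textbf{Estimate of $I_1$:} Let $m_j=2^{-j}\int_{\Om\cap\{2^j<V<2^{j+1}\}}|G\cdot\nabla V|\,dx$. For $0<\eps\le1$ we have
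\[
[\,|G\cdot\nabla V|\,]_\eps\ge\frac\eps4\sum_{j\ge0}2^{-j\eps}m_j .
\]
By Lemma \ref{flux}, the left-hand side tends to zero. Hence $\liminf_jm_j=0$, and $I_1\to0$ along a sequence $k\to\infty$.

\smallskip\noindent
\textbf{Estimate of $I_2$:} Let $\zeta\in C_c^\infty(B)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $\Om$, and put $\phi_k=\zeta(1-\chi_k)$. Then $\psi_k=(1-\phi_k)T_1w$ in $\R^N$, so that
\[
\df\psi_k=(1-\phi_k(y))\,\df(T_1w)-T_1w(x)\,\df\phi_k .
\]
By \eqref{sign} and Lemma \ref{nonlocal},
\[
I_2\le\iint\big(|\df u|^{p-1}+|\df v|^{p-1}\big)|\df\phi_k|\,d\sigma\le C\|\nabla\phi_k\|_{p,V^b}\le C\bigg(k^{b-p+1}+\int_{B\cap\{V>k\}}V^b\,dx\bigg)^{1/p}.
\]
The right-hand side tends to zero, since $b<p-1$.

\smallskip
Letting $k\to\infty$ in \eqref{last}, we find that $\nabla u=\nabla v$ a.e.\ on $\{|w|<1\}$. Hence $\nabla\psi_k=T_1w\,\nabla\chi_k$, and \eqref{b1} gives $\|\nabla\psi_k\|_{L^p}^p\le Ck^{1-p}$. By the Poincar\'e inequality, $\psi_k\to0$ in $L^p(\Om)$. Since $\psi_k\to T_1w$ a.e., we conclude that $u=v$.
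\end{proof}

\begin{Remark}
The second condition in Definition \ref{def} (b) cannot be dropped. Let $p\le N$ and $\Om=B_1(0)\setminus\{0\}$, so that $W_0^{1,p}(\Om)=W_0^{1,p}(B_1(0))$. The functions $\chi_{B_{1/n}}/|B_{1/n}|$ tend to zero as distributions in $\Om$. The corresponding solutions converge to the Green function of the ball.
\end{Remark}

\subsection{Preliminaries}
Throughout this subsection we keep the notation introduced in the proof of Theorem \ref{thm1}. The first lemma shows that the nonlocal term is controlled by a power of $V$ strictly below the critical power $p-1$.

\begin{Lemma}\label{nonlocal}
There is $b\in(0,p-1)$ such that
\begin{equation}\label{nl}
\iint|\df z|^{p-1}|\df\phi|\,d\sigma\le C\|\nabla\phi\|_{p,V^b}\quad\text{for }z\in\{u,v,U\}\text{ and }\phi\in W_0^{1,p}(B).
\end{equation}
The same estimate holds for $z\in\{u_n,v_n,U_n\}$ with $V_n$ in place of $V$. Moreover, $\E(u_n,\phi)\to\E(u,\phi)$ and $\E(v_n,\phi)\to\E(v,\phi)$ for every $\phi\in C_c^\infty(\Om)$.
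\end{Lemma}

\begin{proof}
We prove \eqref{nl}; the argument is the same with the index $n$. Let $W(x,y)=\max\{V(x),V(y)\}$, $\gamma=(1-s)(\beta+1-p)\in(0,1)$ and $b=(p-1)(1-\gamma/2)$. By H\"older's inequality, the left-hand side of \eqref{nl} is at most $I_1^{1/p'}I_2^{1/p}$, where
\[
I_1=\iint|\df z|^pW^{-1+\gamma/2}\,d\sigma\quad\text{and}\quad I_2=\iint|\df\phi|^pW^b\,d\sigma .
\]
\textbf{Estimate of $I_1$:} For $t\ge1$ we have $\|\nabla T_tz\|_{L^p}^p\le Ct$ and $\|T_tz\|_{L^p}^p\le Ct^{p-\beta}$. Also, $\df z=\df T_tz$ on $\{W<t\}$. Applying \eqref{interp} with $r^p=t^{p-\beta-1}$, we get
\[
\iint_{\{W<t\}}|\df z|^p\,d\sigma\le Ct^{1-\gamma}.
\]
Summation over $t=2^j$ gives $I_1\le C$.

\smallskip\noindent
\textbf{Estimate of $I_2$:} By symmetry and \eqref{kernel},
\[
I_2\le C\iint V(x)^b\,|\phi(x+h)-\phi(x)|^p\,|h|^{-N-sp}\,dh\,dx .
\]
We first consider $|h|<4R$, and use $|\phi(x+h)-\phi(x)|^p\le|h|^p\int_0^1|\nabla\phi(x+\lambda h)|^p\,d\lambda$. This part of the integral is at most
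\[
\int_B|\nabla\phi(y)|^p\int_0^1\int_{\{|h|<4R\}}V(y-\lambda h)^b\,|h|^{(1-s)p-N}\,dh\,d\lambda\,dy\le C\|\nabla\phi\|_{p,V^b}^p,
\]
where we applied \eqref{A1} on dyadic shells in $h$. Since $\phi(x+h)=0$ for $x\in B$ and $2R<|h|<4R$, this also shows that $\|\phi\|_{p,V^b}\le C\|\nabla\phi\|_{p,V^b}$. The part where $|h|\ge4R$ is at most $C\|\phi\|_{p,V^b}^p$, because $1\le V^b\le1+V^\beta\chi_{B'}$. This proves \eqref{nl}.

\smallskip
For the last claim, let $W_n(x,y)=\max\{V_n(x),V_n(y)\}$. The functions $J(\df u_n)W_n^{-b/p}$ are bounded in $L^{p'}(d\sigma)$ and converge a.e., hence weakly. By \eqref{b1}, $V_n^{b/p}-V^{b/p}\to0$ in $L^p(\R^N)$. Since $\sup_x\int|\df\phi|^pK\,dy<\infty$, it follows that $W_n^{b/p}\df\phi\to W^{b/p}\df\phi$ strongly in $L^p(d\sigma)$. Hence $\E(u_n,\phi)\to\E(u,\phi)$, and likewise for $v_n$.
\end{proof}

Next we determine a class of test functions for the difference of the two equations.

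\begin{Lemma}\label{test}
Both $u$ and $v$ satisfy \eqref{distr}. There is a vector field $\tau$ on $\Om$ with $\int_\Om|\tau|^{p'}V^{-1}dx<\infty$ such that $Z=G+\tau$ satisfies
\begin{equation}\label{divfree}
\int_\Om Z\cdot\nabla\psi\,dx=\int_\Om G\cdot\nabla\psi\,dx+\E(u,\psi)-\E(v,\psi)=0
\end{equation}
for $\psi\in W_0^{1,p}(\Om)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\operatorname{supp}\psi\Subset\Om$ and $\|\nabla\psi\|_{p,V^a}<\infty$ for some $a\in(p-1,\beta)$;
\item[(ii)] $\psi=0$ a.e.\ on $\{V\ge t\}$ for some $t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{b1} and \eqref{b2}, the fields $\B(\nabla u_n)$ and $\B(\nabla v_n)$ are uniformly integrable, so they converge in $L^1(\Om)$. Together with Lemma \ref{nonlocal}, this gives \eqref{distr} for $u$ and for $v$.

By \eqref{nl} and the Hahn--Banach theorem, there is $\tau$ with $\|\tau\|_{p',V^{-b/(p-1)}}<\infty$ such that
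\[
\E(u,\psi)-\E(v,\psi)=\int_\Om\tau\cdot\nabla\psi\,dx
\]
whenever $\psi\in W_0^{1,p}(\Om)$ and $\|\nabla\psi\|_{p,V^b}<\infty$. Since $b<p-1$, we have $\int_\Om|\tau|^{p'}V^{-1}dx<\infty$.

Now \eqref{divfree} holds for $\psi\in C_c^\infty(\Om)$. If $a>p-1$, then $\|Z\|_{p',V^{-a/(p-1)}}<\infty$ by \eqref{b2}. Hence case (i) follows from Lemma \ref{weights} (a). In case (ii), we approximate $\psi$ as in \eqref{cut}. The approximations vanish on $\{V\ge t\}$, so they fall under case (i) and converge in the weighted norms.
\end{proof}

We record two properties of the means \eqref{mean}. First, $H$ is negligible if $\int_\Om|H|V^{-1}dx<\infty$. Second, $[E]_\eps\le C$ by \eqref{b2}. Consequently, $H$ is negligible if for every $\delta>0$ there is a negligible function $H_\delta$ with $|H|\le\delta E+H_\delta$.

Let
\[
\theta=\frac uV\quad\text{and}\quad\vartheta=\frac vV .
\]
These functions take values in $[-1,1]$. The next lemma is where the homogeneity \eqref{hom} is essential.

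\begin{Lemma}\label{quot}(\textbf{Energy estimate for the quotients})
We have $\theta,\vartheta\in W_0^{1,p}(\Om)$ and
\begin{equation}\label{energy}
\int_\Om\frac{\D(\nabla u,\theta\nabla V)+\D(\nabla v,\vartheta\nabla V)}V\,dx<\infty .
\end{equation}
Moreover, the following functions are negligible:
\begin{equation}\label{negl}
V^p|\nabla\theta|^p,\qquad V^p|\nabla\vartheta|^p,\qquad G\cdot\nabla V-\big(J(\theta)-J(\vartheta)\big)\B(\nabla V)\cdot\nabla V .
\end{equation}
\end{Lemma}

\begin{proof}
The function $\theta_n=u_n/V_n$ belongs to $W_0^{1,p}(\Om)$, and $V_n\nabla\theta_n=\nabla u_n-\theta_n\nabla V_n$. Since $b-p<-1$, \eqref{b2} gives
\begin{equation}\label{thetan}
\|\nabla\theta_n\|_{p,V_n^b}^p\le C\int E_nV_n^{b-p}\,dx\le C .
\end{equation}
Hence $\theta\in W_0^{1,p}(\Om)$ and $V\nabla\theta=\nabla u-\theta\nabla V$.

We test the equation for $u_n$ with $\theta_n$ and the equation for $U_n$ with $|\theta_n|^p/p$. By \eqref{hom},
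\[
\B(\nabla V_n)\cdot\nabla\big(|\theta_n|^p/p\big)=\B(\theta_n\nabla V_n)\cdot\nabla\theta_n .
\]
Subtracting the two identities, we obtain
\[
\int_\Om\frac{\D(\nabla u_n,\theta_n\nabla V_n)}{V_n}\,dx=\int_\Om\Big(f_n\theta_n-F_n\frac{|\theta_n|^p}p\Big)dx-\E(u_n,\theta_n)+\E\Big(U_n,\frac{|\theta_n|^p}p\Big).
\]
The integral on the right is at most $\|f_n\|_{L^1}$. The nonlocal terms are bounded by Lemma \ref{nonlocal} and \eqref{thetan}. The same argument applies to $v_n$, and Fatou's lemma gives \eqref{energy}.

By \eqref{mon},
\[
V^p|\nabla\theta|^p=|\nabla u-\theta\nabla V|^p\le\delta E+C_\delta\D(\nabla u,\theta\nabla V).
\]
Thus $V^p|\nabla\theta|^p$ is negligible, and so is $V^p|\nabla\vartheta|^p$.

To treat the last function in \eqref{negl}, let $0<\delta<1$ and $\lambda_\pm=\theta\pm\delta$. Since $\D(\nabla u,\lambda_\pm\nabla V)\ge0$ and $\nabla u-\lambda_\pm\nabla V=V\nabla\theta\mp\delta\nabla V$, we have
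\[
\pm\big(\B(\nabla u)-J(\lambda_\pm)\B(\nabla V)\big)\cdot\nabla V\le C\delta^{-1}E^{1/p'}V|\nabla\theta| .
\]
Let $\omega_J$ be the modulus of continuity of $J$ on $[-2,2]$. It follows that
\[
\big|\big(\B(\nabla u)-J(\theta)\B(\nabla V)\big)\cdot\nabla V\big|\le\Lambda\,\omega_J(\delta)E+C\delta^{-1}E^{1/p'}V|\nabla\theta| .
\]
The last term is negligible by H\"older's inequality. Since $\delta$ is arbitrary, the left-hand side is negligible. Subtracting the corresponding expression for $v$ completes the proof.
\end{proof}

Up to this point the quotients $\theta$ and $\vartheta$ have been treated separately. We now use Lemma \ref{test}, that is, the fact that $u$ and $v$ have the same source.

\begin{Lemma}\label{flux}
The function $G\cdot\nabla V$ is negligible.
\end{Lemma}

\begin{proof}
Let $\eta\in C_c^\infty(\Om)$ with $0\le\eta\le1$.

\smallskip\noindent
\textbf{Estimate in the interior:} We show that $\eta\,G\cdot\nabla V$ is negligible. Put $\Phi=\eta(\theta-\vartheta)$. By Lemma \ref{quot} and since $V^{p-1}\in L^1(\Om)$, the function $V^p|\nabla\Phi|^p$ is negligible. Also, $[\,|Z|^{p'}]_\eps\le C$.

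Let $\eps>0$ be small and $a=(1+\eps)(p-1)<\beta$. Then
\begin{equation}\label{finite}
\begin{split}
\|V^{-\eps}\nabla\Phi\|_{p,V^a}^p&=\int_\Om V^{p-1-\eps}|\nabla\Phi|^p\,dx<\infty,\\
\|V^{-1-\eps}\nabla V\|_{p,V^a}^p&=\int V^{-1-\eps}|\nabla V|^p\,dx<\infty .
\end{split}
\end{equation}
The function $V^{-\eps}$ lies in $W^{1,p}(B)$, being the limit of the bounded sequence $V_n^{-\eps}$. Hence Lemma \ref{test} (i) applies to $\Phi V^{-\eps}$ and gives
\begin{equation}\label{f1}
[\Phi\,Z\cdot\nabla V]_\eps=\int_\Om V^{-\eps}Z\cdot\nabla\Phi\,dx .
\end{equation}

We claim that the right-hand side of \eqref{f1} tends to zero. Choose $\zeta\in C_c^\infty(\Om)$ with $0\le\zeta\le1$ and $\zeta=1$ in a neighborhood of $\operatorname{supp}\eta$. Let
\[
\Psi_\eps=\sum_{i=1}^N\partial_i\Gamma*(V^{-\eps}\partial_i\Phi),\quad\text{so that}\quad\nabla\Psi_\eps=P(V^{-\eps}\nabla\Phi).
\]
We apply \eqref{comm} with $X=\zeta Z$ and $F=\nabla\Phi$. Since $PF=F$, we obtain
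\begin{equation}\label{f2}
\bigg|\int_\Om V^{-\eps}Z\cdot\nabla\Phi\,dx-\int_\Om\zeta Z\cdot\nabla\Psi_\eps\,dx\bigg|\le C\,\big[\,|Z|^{p'}\big]_\eps^{1/p'}\,\big[V^p|\nabla\Phi|^p\big]_\eps^{1/p}\to0 .
\end{equation}
We have $V^{-\eps}\nabla\Phi\to\nabla\Phi$ in $L^1$, and $\operatorname{supp}\nabla\zeta$ has positive distance from $\operatorname{supp}\Phi$. Therefore $\Psi_\eps\to\Phi=0$ uniformly on $\operatorname{supp}\nabla\zeta$. By \eqref{finite} and Lemma \ref{weights} (b), Lemma \ref{test} (i) applies to $\zeta\Psi_\eps$. Since $Z\in L^1(\Om)$,
\begin{equation}\label{f3}
\int_\Om\zeta Z\cdot\nabla\Psi_\eps\,dx=-\int_\Om\Psi_\eps\,Z\cdot\nabla\zeta\,dx\to0 .
\end{equation}
By \eqref{f1}, \eqref{f2} and \eqref{f3}, we get $[\Phi\,Z\cdot\nabla V]_\eps\to0$.

Since $|\tau|^{p'}$ is negligible, so is $\tau\cdot\nabla V$, by H\"older's inequality. Using the last function in \eqref{negl}, we arrive at
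\[
\Big[\eta\,(\theta-\vartheta)\big(J(\theta)-J(\vartheta)\big)\,\B(\nabla V)\cdot\nabla V\Big]_\eps\to0 .
\]
The function in brackets is nonnegative, so it is negligible. For $\theta,\vartheta\in[-1,1]$ and $\delta>0$ we have
\[
|J(\theta)-J(\vartheta)|\le\delta+C(\delta)(\theta-\vartheta)\big(J(\theta)-J(\vartheta)\big).
\]
Hence $\eta(J(\theta)-J(\vartheta))\B(\nabla V)\cdot\nabla V$ is negligible. By \eqref{negl} again, so is $\eta\,G\cdot\nabla V$.

\smallskip\noindent
\textbf{Estimate near the boundary:} Let $\delta>0$. By tightness, we can choose $\eta$ so that $\int_\Om(1-\eta)F_n\,dx\le\delta$ for all $n$. Take $\zeta_0\in C_c^\infty(B)$ with $0\le\zeta_0\le1$ and $\zeta_0=1-\eta$ in $\Om$. We test the equation for $U_n$ with $\phi=\zeta_0(1-V_n^{-\eps})$.

Note that $0\le1-V_n^{-\eps}\le C\eps V_n^\kappa$. By \eqref{b1} and \eqref{b2},
\[
\int(1-V_n^{-\eps})|\nabla V_n|^{p-1}|\nabla\zeta_0|\,dx\le C(\zeta_0)\eps\quad\text{and}\quad\|\nabla\phi\|_{p,V_n^b}\le C(\zeta_0)\eps .
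\]
By Lemma \ref{nonlocal}, the second bound controls $\E(U_n,\phi)$. Therefore
\[
\frac\eps\Lambda\int\zeta_0V_n^{-1-\eps}|\nabla V_n|^p\,dx\le\delta+C(\zeta_0)\eps .
\]
Fatou's lemma gives $\limsup_{\eps\to0}[(1-\eta)|\nabla V|^p]_\eps\le\Lambda\delta$. By \eqref{negl}, $|G\cdot\nabla V|$ is at most $2\Lambda|\nabla V|^p$ plus a negligible function. Together with the interior estimate, this yields
\[
\limsup_{\eps\to0}\,[\,|G\cdot\nabla V|\,]_\eps\le2\Lambda^2\delta .
\]
Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\section{Comparison, pointwise behavior and the parabolic problem}

In this section we derive three consequences of Theorem \ref{thm1}. Conditions \eqref{kernel}--\eqref{mon} are in force throughout.

\begin{Theorem}\label{thm2}(\textbf{Comparison and stability})
Let $\mu$, $\nu$ and $\mu_j$ be finite signed Radon measures on $\Om$.
\begin{enumerate}
\item[(a)] If $\mu\le\nu$, then $\G[\mu]\le\G[\nu]$ a.e.
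\item[(b)] If $\mu_j\to\mu$ tightly, then $\G[\mu_j]\to\G[\mu]$ in measure.
\end{enumerate}
\end{Theorem}

\begin{proof}
For (a), we use \eqref{canon} with the same $\Om_n$ and $r_n$ for both measures, and apply the comparison principle for finite energy solutions.

For (b), let $\int\varpi\,d|\mu_j|\le M$ for all $j$. For each $j$, the construction \eqref{canon} and Theorem \ref{thm1} provide $f_j\in L^\infty(\Om)$ with $\int\varpi|f_j|\,dx\le2M$ and
\[
\bigg|\int_\Om\phi f_j\,dx-\int_\Om\phi\,d\mu_j\bigg|\le\frac{\|\phi\|_{C^1}}j,\qquad\int_\Om\big|T_1\big(\M^{-1}f_j-\G[\mu_j]\big)\big|\,dx\le\frac1j,
\]
for all $\phi\in C_c^\infty(\Om)$. Then $\M^{-1}f_j$ is an approximating sequence for $\mu$, and Theorem \ref{thm1} applies.
\end{proof}

For the next result, let $K=0$. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ vanishes on sets of zero $p$-capacity and $\mu_s^\pm\ge0$ are concentrated on such sets. By \cite[Sections 2 and 3]{DMOP}, a renormalized solution $u$ of \eqref{main} exists. Every such solution is finite quasieverywhere, and satisfies $T_ku\in W_0^{1,p}(\Om)$ and
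\begin{equation}\label{renorm}
-\dv\B(\nabla T_ku)=\chi_{\{|u|<k\}}\mu_0+\lambda_k^+-\lambda_k^- .
\end{equation}
Here $\lambda_k^\pm$ are nonnegative measures that converge to $\mu_s^\pm$ against all bounded continuous functions as $k\to\infty$.

We also use three facts on nonnegative $\B$-superharmonic functions; see \cite[Chapter 7]{HKM} and \cite{KM}. The truncations $T_ku$ are weak supersolutions. The measures $-\dv\B(\nabla T_ku)$ converge in the sense of distributions to a Radon measure, called the Riesz measure of $u$. Two such functions that agree a.e.\ agree everywhere.

\begin{Theorem}\label{thm3}(\textbf{Renormalized solutions and pointwise behavior})
Let $K=0$.
\begin{enumerate}
\item[(a)] For every finite signed Radon measure $\mu$, problem \eqref{main} has exactly one renormalized solution, namely $\G[\mu]$.
\item[(b)] Let $u,v\ge0$ be $\B$-superharmonic in $\Om$ and bounded outside a compact subset of $\Om$, with $T_ku,T_kv\in W_0^{1,p}(\Om)$ for all $k$. If they have the same finite Riesz measure, then $u(x)=v(x)$ at every point $x\in\Om$.
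\end{enumerate}
\end{Theorem}

\begin{proof}
(a) By Prokhorov's theorem, the sequences $\lambda_k^\pm$, $k\in\mathbb N$, satisfy condition (b) of Definition \ref{def}. Hence the right-hand side of \eqref{renorm} converges tightly to $\mu$. Thus $T_ku$ is an approximating sequence for $\mu$, and $u=\G[\mu]$.

(b) Let $\mu$ be the common Riesz measure. For large $k$, the nonnegative measures $-\dv\B(\nabla T_ku)$ coincide with $\mu$ outside a fixed compact set. Since they converge to $\mu$ as distributions, they converge tightly. Hence $u=\G[\mu]$ a.e., and the same holds for $v$.
\end{proof}

Taking a Dirac mass in (b), we see that the Green function is unique also for measurable coefficients.

We finally turn to \eqref{par}. Let $p>\frac{2N}{N+1}$, so that $W_0^{1,p}(\Om)\subset L^2(\Om)$ and $\beta_*>1$. For $f_n,u_{0,n}\in L^2(\Om)$, let $u_n\in L^p(0,T;W_0^{1,p}(\Om))\cap C([0,T];L^2(\Om))$ be the weak solution of
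\begin{equation}\label{parn}
\partial_tu_n+\M u_n=f_n\ \text{ in }\Om\times(0,T),\qquad u_n(\cdot,0)=u_{0,n}.
\end{equation}

\begin{Theorem}\label{thm4}(\textbf{Parabolic uniqueness})
Let $p>\frac{2N}{N+1}$. Assume that $f_n\to\mu$ tightly and $u_{0,n}\to u_0$ in $L^1(\Om)$. Then the solutions of \eqref{parn} converge in $C([0,T];L^1(\Om))$, and the limit depends only on $\mu$ and $u_0$.
\end{Theorem}

\begin{proof}
Since two sequences of data can be interlaced, it suffices to prove convergence. We follow the scheme of Brezis--Pazy \cite{BP} and write $\|\cdot\|_1$ for the norm of $L^1(\Om)$.

The operator $A_nz=\M z-f_n$, with domain $\{z\in W_0^{1,p}(\Om):\M z\in L^2(\Om)\}$, is maximal monotone in $L^2(\Om)$. Its semigroup $S_n(t)$ satisfies $u_n(t)=S_n(t)u_{0,n}$; see \cite[Chapter IV]{Sho}. Let $R_{n,\lambda}=(I+\lambda A_n)^{-1}$. Testing with $\delta^{-1}T_\delta(z-z')$ and letting $\delta\to0$ shows that $A_n$ is accretive in $L^1(\Om)$. Hence $R_{n,\lambda}$ and $S_n(t)$ are $L^1$-contractions. By the Crandall--Liggett estimates \cite{CL}, for $z$ in the domain of $A_n$,
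\begin{equation}\label{CL}
\|S_n(t)z-R_{n,t/m}^mz\|_1\le\frac{2t}{\sqrt m}\|A_nz\|_1,\qquad\|S_n(t)z-S_n(t')z\|_1\le|t-t'|\,\|A_nz\|_1 .
\end{equation}

\smallskip\noindent
\textbf{Convergence of the resolvents:} Let $\lambda>0$ and let $h_n\in L^2(\Om)$ converge to $h$ in $L^1(\Om)$. We claim that $z_n=R_{n,\lambda}h_n$ converges in $L^1(\Om)$. We have $\|z_n\|_1\le\|h_n\|_1+\lambda\|f_n\|_1$ and $\M z_n=f_n+(h_n-z_n)/\lambda$. By Lemma \ref{compact} and since $\beta_*>1$, the sequence $z_n$ is relatively compact in $L^1(\Om)$. By Theorem \ref{thm1}, every limit point $z$ satisfies
\[
z=\G[\mu+(h-z)/\lambda].
\]
Let $z$ and $z'$ be two limit points. Put $y_n=\M^{-1}(f_n+T_n(h-z)/\lambda)$, and define $y_n'$ from $z'$ in the same way. By Theorem \ref{thm1}, $y_n\to z$ and $y_n'\to z'$ in measure. Testing with $T_1(y_n-y_n')$ gives
\[
0\le\int_\Om\big(T_n(h-z)-T_n(h-z')\big)T_1(y_n-y_n')\,dx\to-\int_\Om(z-z')T_1(z-z')\,dx .
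\]
Hence $z=z'$, and the claim follows.

\smallskip\noindent
\textbf{Convergence of the solutions:} Fix $h\in W_0^{1,p}(\Om)$ and $\lambda>0$, and let $z_n=R_{n,\lambda}h$. Then $\|A_nz_n\|_1=\|h-z_n\|_1/\lambda$ is bounded. By the previous step, $R_{n,t/m}^mz_n$ converges in $L^1(\Om)$ for all fixed $t$ and $m$. By \eqref{CL}, $S_n(t)z_n$ converges in $L^1(\Om)$, uniformly for $t\in[0,T]$.

Let $h_\lambda=(I+\lambda\M)^{-1}h$. Testing with $h_\lambda-h$ shows that $\|h_\lambda-h\|_{L^2}^2\le C(h)\lambda$. Since $z_n=(I+\lambda\M)^{-1}(h+\lambda f_n)$, the contraction property gives
\[
\sup_{0\le t\le T}\|u_n(t)-S_n(t)z_n\|_1\le\|u_{0,n}-h\|_1+\|h-h_\lambda\|_1+\lambda\|f_n\|_1 .
\]
The upper limit of the right-hand side as $n\to\infty$ is arbitrarily small if we first choose $h$ close to $u_0$ and then $\lambda$ small. Hence $u_n$ is a Cauchy sequence in $C([0,T];L^1(\Om))$.
\end{proof}

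\end{document}
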